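\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Regular triangulations]{Regular triangulations, blowups and
semistable reduction in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dilation factor in the theorem of Knudsen, Mumford and
Waterman on regular unimodular triangulations cannot be bounded in terms of
the dimension. It is already unbounded for empty tetrahedra. We deduce that the
degree of the base change in projective semistable reduction of threefolds is
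unbounded, even for reduced special fibres. We show that projective toric
resolutions of four dimensional terminal quotient singularities need
arbitrarily large discrepancies. We give an example of an abelian group
$G\subset SL(4,\CC)$ such that $\CC^4/G$ has a crepant resolution but no
projective one.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A theorem of Knudsen, Mumford and Waterman \cite{KKMS} says that every lattice
polytope $P$ has a dilation $cP$ which admits a regular unimodular
triangulation. This is the combinatorial core of semistable reduction. There
$c$ is the degree of a base change, unimodularity makes the new total space
smooth, and regularity makes it projective over the old one. The proof gives a
factor $c$ that depends on $P$. It is an old question whether $c$ can be chosen
in terms of the dimension alone, see \cite{BG,SZ,HPPS}. The question has two
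forms, according as regularity is kept or dropped.

In dimension at most two the factor $c=1$ works. In dimension three, Kantor and
Sarkaria \cite{KS} proved that $4P$ always has a unimodular triangulation, and
Santos and Ziegler \cite{SZ} proved the same for every $c\ge6$. These
constructions do not provide regularity. In higher dimension, Bruns and
Gubeladze \cite{BG} found a uniform factor for unimodular covers. Haase,
Paffenholz, Piechnik and Santos \cite{HPPS} bounded $c$ in terms of the
dimension and the volume. Liu \cite{Liu} showed that all sufficiently large
dilations of a given polytope have unimodular triangulations. As far as we
know, no lower bound that grows with the volume was available in any dimension.

In this article we settle the question for regular triangulations. The answer
is negative in every dimension $d\ge3$ (Corollary \ref{nouniform}). Let
$T(p,q)$ be the tetrahedron with vertices $(0,0,0)$, $(1,0,0)$, $(0,0,1)$ and
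$(p,q,1)$, where $0<p<q$ are coprime. Let $\ell(p,q)$ be the number of
divisions in the Euclidean algorithm for $q$ and $p$. We prove that if
$cT(p,q)$ has a regular unimodular triangulation, then
\[
\ell(p,q)<2c\,(3\log_2c+8),
\]
see Theorem \ref{dilation}. So for most pairs $(p,q)$, and in particular for
consecutive Fibonacci numbers, $c$ is at least a constant times
$\log q/\log\log q$.

Our language follows the treatment of blowups of quasitoric orbifolds by
Ganguli and Poddar \cite{GP}. They view a blowup as the insertion of a lattice
vector $\sum b_j\lambda_j$, and keep track of two quantities. One is the sum
$\sum b_j$, which measures the failure to be crepant. The other is the order of
a local group, which is a determinant. We show that over the singularity
$\frac1q(1,-1,p,-p)$ these quantities cannot both be kept small, however many
blowups are made (Theorem \ref{main}). The statement about dilations is a
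special case.

Another special case is that projective toric resolutions of these
singularities need unbounded discrepancies (Theorem \ref{resolution}). In other
words, regular unimodular triangulations of four dimensional cones need long
vectors. Bruns and von Thaden \cite{BvT} obtained upper bounds for the lengths,
in terms of the multiplicity, by stellar subdivisions. Our result shows that for
such triangulations some dependence on the multiplicity is unavoidable. We also
prove a lower bound for the degree of the base change in projective semistable
reduction, where the reduction is not assumed to be toric (Theorem
\ref{semistable}). An example related to the McKay correspondence is given in
section \ref{example}.

As in \cite{KS} and \cite{SZ}, we cut the tetrahedron into parallel slices.
Legendre duality turns the slices into plane tropical curves; this is a form of
the Cayley trick \cite{HRS}. The first curve consists of vertical lines and the
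last of horizontal lines. A bound on the local groups limits the change of
direction between edges of consecutive curves that meet. The new step is Lemma
\ref{transfer}. It says that convexity forces each curve to inherit, from the
preceding one, a barrier of nearly vertical edges. Such a barrier need not be
connected, and we define it by a device modelled on the games of Schmidt
\cite{Sch}.

Regularity is essential to our argument. We do not settle the question for
triangulations that need not be regular, in dimension four or more. Nor do we
prove an upper bound that matches our lower bound.

\section{Toric orbifolds}\label{orbifolds}

In this section we fix the language and describe the orbifolds that we study.
We refer to \cite{CLS} for toric geometry.

\subsection{Triangulations}
Let $N$ be a lattice of rank $n$, and let $C\subset N\otimes\RR$ be a rational
simplicial cone of dimension $n$. A triangulation of $C$ is a fan of rational
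simplicial cones with support $C$. It is called regular if there is a convex
function $\psi$ on $C$ whose maximal domains of linearity are the maximal cones.
This holds exactly when the corresponding toric morphism is projective.

Regular triangulations of a polytope are defined in the same way, using affine
functions. A triangulation of a lattice polytope is unimodular if the vertices
of each maximal simplex form an affine basis of the lattice.

\begin{defn}
A marking of a triangulation of $C$ is a choice of a nonzero vector of $N$ on
each ray. These vectors are called characteristic vectors. They need not be
primitive. The local group of a maximal cone $\sigma$ with characteristic
vectors $\lambda_1,\ldots,\lambda_n$ is
$G_\sigma=N/\langle\lambda_1,\ldots,\lambda_n\rangle$. We denote its order by
$o(G_\sigma)$.
\end{defn}

\subsection{Blowups}\label{blowups}
Suppose $\lambda_1,\ldots,\lambda_k$ span a cone of the triangulation, and let
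$\lambda_0=\sum b_j\lambda_j$ be a vector of $N$ with all $b_j>0$. The blowup at
$\lambda_0$ is the stellar subdivision that inserts this vector. Replacing
$\lambda_i$ by $\lambda_0$ in a maximal cone multiplies the order of the local
group by $b_i$. The blowup is crepant if $\sum b_j=1$. This is the local form of
the construction in \cite{GP}. A blowup of a regular triangulation is regular.

\subsection{The orbifolds $X(p,q)$}\label{xpq}
From now on $0<p<q$ are coprime integers, and
\begin{equation}
N=\ZZ^4+\ZZ\cdot\tfrac1q(1,-1,p,-p),\qquad C=\RR^4_{\ge0}.
\end{equation}
The toric variety $X(p,q)$ of this cone is the quotient of $\CC^4$ by the cyclic
group of order $q$ with weights $(1,-1,p,-p)$. It is an isolated Gorenstein
terminal singularity.

Let $b_1,\ldots,b_4$ be the coordinates on $\RR^4$, and put
\begin{equation}
h=b_1+b_2+b_3+b_4,\qquad s=b_1+b_2 .
\end{equation}
For a nonzero $\lambda\in C\cap N$ we call $h(\lambda)$ the height, and
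$s(\lambda)/h(\lambda)$ the level, of $\lambda$. If $\lambda$ is primitive, the
corresponding divisor over $X(p,q)$ has discrepancy $h(\lambda)-1$.

The map $(s,h):N\to\ZZ^2$ is onto. Denote its kernel by $L$. In the coordinates
$(x,y)=(b_3,b_1)$ we have
\begin{equation}
L=\ZZ^2+\ZZ\cdot\tfrac1q(p,1).
\end{equation}
We write $\det_L$ for the determinant with respect to a basis of $L$.

Let $T=C\cap\{h=1\}$. Put $\theta=s$. In the coordinates $(x,y,\theta)$,
\begin{equation}\label{T}
T=\{0\le\theta\le1,\ \ 0\le x\le1-\theta,\ \ 0\le y\le\theta\},
\end{equation}
and the lattice $N\cap\{h=1\}$ is $L\times\ZZ$. Using the basis $(1,0)$,
$\frac1q(p,1)$ of $L$, one finds that $T$ is equivalent to the tetrahedron
$T(p,q)$ of section \ref{intro}. It has normalized volume $q$, and it is empty,
that is, its only lattice points are its vertices. By a theorem of White
\cite{Wh}, every empty tetrahedron of normalized volume greater than one arises
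in this way.

\section{Slices}\label{slices}

Throughout this section we fix a regular marked triangulation of $C$, with
convex function $\psi$. We assume that every characteristic vector has height at
most $c$, and that every local group has order at most $\mu$. Let
\begin{equation}\label{levels}
0=\theta_0<\theta_1<\cdots<\theta_m=1
\end{equation}
be the levels of the characteristic vectors. The triangulation of $C$ induces a
regular triangulation of $T$, whose vertices lie in the planes
$\theta=\theta_j$.

\subsection{Horizontal directions}
Let $\sigma$ be a maximal cone. A facet of the tetrahedron $\sigma\cap T$ is
called horizontal if $\theta$ is constant on it. Any other facet is parallel to
a primitive vector of $L$, which is unique up to sign. We call these vectors the
directions of $\sigma$.

\begin{lemma}\label{directions}
If $e$ and $e'$ are directions of the same maximal cone, then
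$|\det_L(e,e')|\le\mu c^2$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\ldots,\lambda_4$ be the characteristic vectors of the cone
$\sigma$, and put $o=o(G_\sigma)$. Let $w_1,\ldots,w_4$ be the dual basis. The
forms $ow_i$ are integral on $N$. We may assume that $e$ and $e'$ belong to the
facets $w_1=0$ and $w_2=0$. Then the restrictions of $ow_1$ and $ow_2$ to $L$ are
nonzero integer multiples of $\det_L(e,\cdot)$ and $\det_L(e',\cdot)$. Hence
$|\det_L(e,e')|$ is at most the absolute value $\Delta$ of the determinant of
$(ow_1,ow_2):L\to\ZZ^2$.

Since $(s,h):N\to\ZZ^2$ is onto with kernel $L$, the number $\Delta$ is also the
absolute value of the determinant of $(ow_1,ow_2,s,h):N\to\ZZ^4$. We evaluate
this map on the $\lambda_i$, which span a sublattice of index $o$. This gives
\[
o\Delta=o^2\,|s(\lambda_3)h(\lambda_4)-s(\lambda_4)h(\lambda_3)|.
\]
As $0\le s(\lambda_i)\le h(\lambda_i)\le c$, we get $\Delta\le\mu c^2$.
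\end{proof}

\subsection{Dual curves}
Let $f$ be a convex function on the $(\xi,\eta)$-plane which is the maximum of
finitely many affine functions. Its maximal domains of linearity are closed
convex polygons, possibly unbounded. We call them regions. The union $\Gamma$ of
their boundaries is called the curve of $f$. It is a finite union of closed
edges, which are segments, rays or lines.

\begin{defn}
The tilt of an edge is the number $|d\xi/d\eta|\in[0,\infty]$ computed along the
edge.
\end{defn}

Thus a vertical edge has tilt $0$ and a horizontal edge has tilt $\infty$. An
edge perpendicular to the vector $(x,y)$ has tilt $|y/x|$.

Let $T_j$ be the slice of $T$ at $\theta=\theta_j$. Define
\begin{equation}\label{fj}
f_j(\xi,\eta)=\max_{(x,y)\in T_j}\big(x\xi+y\eta-\psi(x,y,\theta_j)\big),
\end{equation}
and let $\Gamma_j$ be the curve of $f_j$. For a point $z=(\xi,\eta)$, let
$F_j(z)\subset T_j$ be the set on which the maximum is attained. By Legendre
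duality, each edge of $\Gamma_j$ through $z$ is perpendicular to a one
dimensional face of $F_j(z)$.

By \eqref{T}, the function $f_0$ depends only on $\xi$, the function $f_m$
depends only on $\eta$, and neither is affine. So $\Gamma_0$ is a nonempty union
of vertical lines, and all edges of $\Gamma_m$ are horizontal. After a
translation of the plane we assume that $\Gamma_0$ contains the line $\xi=0$.
Along this line the slope of $f_j$ increases from $0$ to $\theta_j$. Therefore
$\Gamma_j$ meets the line $\xi=0$ for every $j$.

\begin{lemma}\label{crossing}
Suppose an edge of $\Gamma_j$ meets an edge of $\Gamma_{j+1}$. Then these edges
are perpendicular to nonzero vectors $e,e'\in L$ with
$|\det_L(e,e')|\le\mu c^2$.
\end{lemma}

\begin{proof}
Let $z=(\xi,\eta)$ be a common point of the two edges. Let $g(\theta)$ be the
minimum of $\psi-x\xi-y\eta$ on the slice of $T$ at $\theta$. The epigraph of $g$
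is a linear image of the epigraph of $\psi|_T$. So $g$ is convex and piecewise
affine, and it can bend only at the levels \eqref{levels}. Hence there is an
affine function $\alpha(\theta)\le g(\theta)$ which equals $g$ on
$[\theta_j,\theta_{j+1}]$.

The affine function $x\xi+y\eta+\alpha(\theta)$ supports $\psi$ on $T$. The set
where it equals $\psi$ is therefore a face of a tetrahedron $\sigma\cap T$. The
slices of this face at $\theta_j$ and $\theta_{j+1}$ are $F_j(z)$ and
$F_{j+1}(z)$. So each of our two edges is perpendicular to a one dimensional face
of a slice of $\sigma\cap T$.

Such a face lies in a facet of $\sigma\cap T$. If that facet is horizontal, then
the face is one of its sides, and so it also lies in a facet which is not
horizontal. In either case it is parallel to a direction of $\sigma$. Now apply
Lemma \ref{directions}.
\end{proof}

\section{Barriers}\label{barriers}

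This section is about convex functions on the plane, and no lattice is involved.
A position is a triple $(\xi,\eta,r)$ with $r>0$. One may think of a game in which
an opponent changes $\eta$ by at most $r$, we answer by changing $\xi$ by at most
$Kr$, and then $r$ is halved. Our aim is to converge to a point of a given set.

\begin{defn}\label{barrier}
Let $K>0$. A closed set $E\subset\RR^2$ is a $K$-barrier if there is a set $\cS$
of positions with the following properties.
\begin{enumerate}
\item $(0,0,r)\in\cS$ for all sufficiently large $r$.
\item If $(\xi,\eta,r)\in\cS$ and $|\eta'-\eta|\le r$, then
$(\xi',\eta',r/2)\in\cS$ for some $\xi'$ with $|\xi'-\xi|\le Kr$.
\item If a sequence in $\cS$ converges to $(\xi,\eta,0)$, then $(\xi,\eta)\in E$.
\end{enumerate}
We call $\cS$ a $K$-screen for $E$.
\end{defn}

The line $\xi=0$ is a $K$-barrier for every $K$, with the screen consisting of
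all positions $(0,\eta,r)$. A $K$-barrier is a $K'$-barrier for every $K'\ge K$.
A closed set that contains a $K$-barrier is a $K$-barrier.

\begin{lemma}\label{block}
Let $\cS$ be a $K$-screen for $E$, and let $(\xi,\eta,r)\in\cS$. Let $\varphi$ be
a $\frac1{2K}$-Lipschitz function on $[\xi-2Kr,\xi+2Kr]$ with
$|\varphi(\xi)-\eta|\le r$. Then $E$ contains a point $(v,\varphi(v))$. In
particular a barrier is not empty.
\end{lemma}

\begin{proof}
Put $r_n=2^{-n}r$ and $(\xi_0,\eta_0)=(\xi,\eta)$. We construct positions
$(\xi_n,\eta_n,r_n)\in\cS$ with
\[
\eta_{n+1}=\varphi(\xi_n),\qquad|\xi_{n+1}-\xi_n|\le Kr_n .
\]
The second condition keeps $\xi_n$ in the domain of $\varphi$. Property (2)
provides the next position as long as $|\varphi(\xi_n)-\eta_n|\le r_n$. For $n=0$
this is assumed. For $n\ge1$ the left side equals
$|\varphi(\xi_n)-\varphi(\xi_{n-1})|\le r_{n-1}/2=r_n$. The $\xi_n$ converge to
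some $v$, and the $\eta_n$ converge to $\varphi(v)$. By property (3) the limit
lies in $E$. For the last statement take $\varphi$ constant.
\end{proof}

\begin{lemma}\label{concave}
Let $g:[-A,A]\to[0,\infty]$ be concave. Suppose $g(u_0)\le B<\infty$ for some
$u_0$ with $|u_0|\le A/2$. Then $g\le4B$, and $g$ is $(8B/A)$-Lipschitz on
$[-A/2,A/2]$.
\end{lemma}

\begin{proof}
For $u>u_0$, concavity gives
$g(u_0)\ge\frac{u_0+A}{u+A}\,g(u)\ge\frac14g(u)$. The case $u<u_0$ is symmetric.
A slope of $g$ at a point of $[-A/2,A/2]$ lies between the slopes of the chords
from that point to the two ends of the graph. These have absolute value at most
$4B/(A/2)$.
\end{proof}

\begin{lemma}\label{transfer}
Let $E$ be a $K$-barrier. Let $\Gamma$ be the curve of a convex function, and
assume that $\Gamma$ meets the line $\xi=0$. Suppose every edge of $\Gamma$ that
meets $E$ has tilt at most $K$. Then the union $E'$ of the edges of $\Gamma$ of
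tilt at most $320K$ is a $320K$-barrier.
\end{lemma}

\begin{proof}
After rescaling $\xi$ we may assume $K=1$. Let $\cS$ be a $1$-screen for $E$. We
define two sets of positions.

Let $\cS_1$ consist of those $(\xi,\eta,r)$ for which $(\xi,\eta,40r)\in\cS$ and
the vertical segment $\{\xi\}\times[\eta-4r,\eta+4r]$ meets $\Gamma$.

Let $\cS_2$ consist of those $(\xi,\eta,r)$ for which $E'$ contains an arc
\[
\{(\gamma(u),u):|u-\eta|\le2r\},
\]
where $\gamma$ is $320$-Lipschitz and $\gamma(\eta)=\xi$.

We claim that $\cS_1\cup\cS_2$ is a $320$-screen for $E'$. Property (1) holds
because $\Gamma$ meets the line $\xi=0$. Consider property (3). A limit of
positions in $\cS_1$ with $r\to0$ lies in $E\cap\Gamma$, which is contained in
$E'$ by hypothesis. A limit of positions in $\cS_2$ lies in $E'$ because $E'$ is
closed. For a position in $\cS_2$, property (2) holds with $\xi'=\gamma(\eta')$.

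It remains to verify (2) for $(\xi,\eta,r)\in\cS_1$. Let $|\eta'-\eta|\le r$.
Since $\cS$ is a screen, there is $\xi''$ with $|\xi''-\xi|\le40r$ and
$(\xi'',\eta',20r)\in\cS$. If $(\xi'',\eta',r/2)\in\cS_1$, we are done. Otherwise
the segment $\{\xi''\}\times[\eta'-2r,\eta'+2r]$ misses $\Gamma$, so it lies in
the interior $R^\circ$ of a region $R$.

The rest of the argument does not use property (1). So we may translate and
dilate the plane to arrange that $(\xi'',\eta')=(0,0)$ and $r=2$. Then
\begin{equation}\label{normalized}
(0,0,40)\in\cS,\qquad\{0\}\times[-4,4]\subset R^\circ .
\end{equation}
Moreover, by the definition of $\cS_1$, there is a point
\begin{equation}\label{nearpoint}
(\xi,b)\in\Gamma\quad\text{with}\quad|\xi|\le80,\ \ |b|\le10 .
\end{equation}
There are two cases.

\emph{Case 1: the segment $[-160,160]\times\{0\}$ is not contained in
$R^\circ$.} Then $(w,0)\in\partial R$ for some $w$ with $0<|w|\le160$. By symmetry
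assume $w>0$. For $|u|\le4$ put
\[
\gamma(u)=\sup\{v:(v,u)\in R\}.
\]
This function is concave, it is positive by \eqref{normalized}, and
$\gamma(0)=w$. By Lemma \ref{concave}, with $A=4$ and $B=160$, it is finite and is
$320$-Lipschitz on $[-2,2]$. The corresponding arc is a polygonal path in
$\partial R$. It is therefore covered by edges of $\Gamma$ of tilt at most $320$.
So $(w,0,1)\in\cS_2$. As $|w-\xi|\le240\le320r$, property (2) holds with $\xi'=w$.

\emph{Case 2: the segment $[-160,160]\times\{0\}$ is contained in $R^\circ$.} The
point \eqref{nearpoint} is not in $R^\circ$, so $b\ne0$. By symmetry assume
$b>0$. For $|v|\le160$ put
\[
\varphi(v)=\sup\{u:(v,u)\in R\}.
\]
This function is concave and positive. We have $\varphi(\xi)\le b\le10$, because
$(\xi,0)\in R^\circ$ and $(\xi,b)\notin R^\circ$. By Lemma \ref{concave}, with
$A=160$ and $B=10$, we get $\varphi\le40$, and $\varphi$ is $\frac12$-Lipschitz on
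$[-80,80]$. Lemma \ref{block}, applied to the position $(0,0,40)$, shows that the
graph of $\varphi$ over $[-80,80]$ meets $E$. But this graph is a polygonal path
in $\partial R$, covered by edges of tilt at least $2$. This contradicts the
hypothesis, so Case 2 does not occur.
\end{proof}

\section{Continued fractions}\label{euclid}

We now show that two vectors of $L$ with very different slopes have a large
determinant. Write the Euclidean algorithm as
\begin{equation}
x_{-1}=q,\quad x_0=p,\quad x_{i+1}=x_{i-1}-d_{i+1}x_i,\quad0\le x_{i+1}<x_i .
\end{equation}
It ends with $x_{\ell-1}=1$ and $x_\ell=0$, where $\ell=\ell(p,q)$. Put
\begin{equation}
y_{-1}=0,\quad y_0=1,\quad y_{i+1}=y_{i-1}+d_{i+1}y_i ,
\end{equation}
and define
\begin{equation}
t_i=y_i/x_{i-1},\qquad0\le i\le\ell .
\end{equation}
The $x_i$ decrease and the $y_i$ do not decrease. It follows from the recursions
that, for $0\le i\le\ell-2$,
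\begin{equation}\label{growth}
y_{i+2}\ge2y_i,\qquad x_{i-1}\ge2x_{i+1},\qquad t_{i+2}\ge4t_i .
\end{equation}

\begin{lemma}\label{gap}
Let $i\ge0$, $n\ge1$ and $i+2n\le\ell$. Let $e$ and $e'$ be nonzero vectors of
$L$. Suppose the slope $|y/x|$ is at most $t_i$ for $e$, and at least $t_{i+2n}$
for $e'$. Then $|\det_L(e,e')|\ge\frac38\cdot2^n$.
\end{lemma}

\begin{proof}
We work in the lattice $qL\subset\ZZ^2$, which has covolume $q$. Put
$v_k=((-1)^kx_k,y_k)$. The vectors $v_{-1},v_0$ form a basis of $qL$, and
$v_{k+1}=v_{k-1}+d_{k+1}v_k$. So $v_{k-1},v_k$ form a basis for $0\le k\le\ell$.
In particular
\begin{equation}\label{covolume}
q=x_{k-1}y_k+x_ky_{k-1}\le2x_{k-1}y_k .
\end{equation}

Let $(x,y)=\alpha v_{k-1}+\beta v_k$ be a nonzero vector of $qL$. If $\beta\ne0$
and $\alpha\beta\ge0$, then $|y|\ge y_k$. Otherwise $\alpha\ne0$ and
$\alpha\beta\le0$, and then $|x|\ge x_{k-1}$. Since one of these two inequalities
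always holds, we have
\begin{equation}\label{minima}
\begin{array}{ll}
|x|\ge x_{k-1}&\text{if }|y|\le t_k|x|,\\[2pt]
|y|\ge y_k&\text{if }|y|\ge t_k|x|.
\end{array}
\end{equation}

Now write $qe=(x,y)$ and $qe'=(x',y')$. By \eqref{growth},
$|x'y|\le(t_i/t_{i+2n})|xy'|\le\frac14|xy'|$. Using \eqref{minima},
\eqref{growth} and \eqref{covolume} in turn, we obtain
\[
|xy'-x'y|\ \ge\ \tfrac34\,x_{i-1}y_{i+2n}\ \ge\ \tfrac34\,2^nx_{i-1}y_i\ \ge\
\tfrac38\,2^nq .
\]
The left side equals $q\,|\det_L(e,e')|$.
\end{proof}

\section{Dilations and resolutions}\label{results}

\begin{theorem}\label{main}
Consider a regular marked triangulation of the cone of $X(p,q)$. Suppose the
characteristic vectors have height at most $c$ and occupy $m+1$ levels, and the
local groups have order at most $\mu$. Then
\[
\ell(p,q)<2m\big(\log_2(\mu c^2)+8\big).
\]
\end{theorem}

\begin{proof}
Put $D=\mu c^2$, $n=\lceil\log_2 3D\rceil$ and $k=2n+10$. Then
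$\frac38\cdot2^n>D$ and $k<2(\log_2D+8)$. So it suffices to show that $\ell<mk$.
Suppose that $\ell\ge mk$.

Let $\Gamma_0,\ldots,\Gamma_m$ be the curves of section \ref{slices}. Let $E_j$ be
the union of the edges of $\Gamma_j$ of tilt at most $t_{jk}$. We prove by
induction that $E_j$ is a $t_{jk}$-barrier. This is true for $j=0$, since $E_0$
contains the line $\xi=0$.

Assume it for some $j<m$, and put $K=t_{jk+2n}$. Then $E_j$ is a $K$-barrier.
Suppose an edge of $\Gamma_{j+1}$ meets an edge of $\Gamma_j$ of tilt at most
$t_{jk}$. By Lemma \ref{crossing}, the two edges have normal vectors in $L$ whose
determinant is at most $D$ in absolute value. The tilt of an edge is the slope of
its normal. So by Lemma \ref{gap} the edge of $\Gamma_{j+1}$ has tilt less than
$K$. By Lemma \ref{transfer}, the edges of $\Gamma_{j+1}$ of tilt at most $320K$
form a $320K$-barrier. By \eqref{growth},
\[
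t_{(j+1)k}\ge4^5K\ge320K .
\]
Hence $E_{j+1}$ is a $t_{(j+1)k}$-barrier. This completes the induction.

In particular $E_m$ is not empty. But all edges of $\Gamma_m$ are horizontal, and
$t_{mk}$ is finite. This is a contradiction.
\end{proof}

\subsection{Dilations}

\begin{theorem}\label{dilation}
If $cT(p,q)$ has a regular unimodular triangulation, then
\[
\ell(p,q)<2c\,(3\log_2c+8).
\]
\end{theorem}

\begin{proof}
The polytope $cT$ is $C\cap\{h=c\}$, with the lattice $N\cap\{h=c\}$. The cones
over the simplices form a regular triangulation of $C$. We mark it by the vertices
of the given triangulation. They have height $c$, and their levels are multiples
of $1/c$, so $m\le c$. The differences of the vertices of a unimodular tetrahedron
generate $N\cap\{h=0\}$. Hence every local group has order $c$. Apply Theorem
\ref{main} with $\mu=c$.
\end{proof}

\begin{corollary}\label{nouniform}
There is a constant $\kappa>0$ with the following property. For every $d\ge3$
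there are empty lattice $d$-simplices $P$, of arbitrarily large normalized volume
$V$, such that $cP$ has no regular unimodular triangulation for any positive
integer
\[
c\le\kappa\,\frac{\log V}{\log\log V}.
\]
In particular, for $d\ge3$ the factor in the theorem of Knudsen, Mumford and
Waterman cannot be bounded in terms of $d$.
\end{corollary}

\begin{proof}
Let $F_1=F_2=1,\ F_3=2,\ldots$ be the Fibonacci numbers. For $k\ge2$ we have
$\ell(F_k,F_{k+1})=k-1$, while $\log F_{k+1}\le k$. So for $d=3$ the claim follows
from Theorem \ref{dilation}, with $P=T(F_k,F_{k+1})$ and $k$ large.

For $d>3$, take an iterated lattice pyramid of height one over this tetrahedron.
It is empty, it has the same normalized volume, and it has the tetrahedron as a
face. A regular unimodular triangulation of a polytope restricts to one of each
face.
\end{proof}

\begin{remark}
The Fibonacci tetrahedra are not exceptional. Dixon \cite{Di} proved that
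$\ell(p,q)$ is asymptotic to $12\pi^{-2}\log2\cdot\log q$ on a set of pairs of
density one. So a bound of the same order holds for almost all $T(p,q)$.
\end{remark}

\subsection{Resolutions}

\begin{theorem}\label{resolution}
Suppose $X(p,q)$ has a projective toric resolution in which every exceptional
divisor has discrepancy at most $c-1$, where $c$ is a positive integer. Then
\[
\ell(p,q)<4c^2(\log_2c+4).
\]
\end{theorem}

\begin{proof}
Mark the fan of the resolution by primitive vectors. Their heights are at most
$c$, and the local groups are trivial. The levels are fractions in $[0,1]$ with
denominator at most $c$, so $m\le c^2$. Apply Theorem \ref{main} with $\mu=1$.
\end{proof}

In particular the theorem applies to every resolution obtained by the blowups of
section \ref{blowups}. Thus for each $c$ there is a four dimensional simplicial
cone which cannot be made unimodular by stellar subdivisions with vectors of
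height at most $c$.

\section{Semistable reduction}\label{reduction}

The character $h$ defines a function $f:X(p,q)\to\CC$, which is the product of the
four coordinates of $\CC^4$. Its special fibre is reduced, and its other fibres
are three dimensional tori. Let $X_c$ be the normalization of the base change
$u^c=f$. This is the toric variety of the cone $C$ for the lattice
\begin{equation}
N_c=\{\lambda\in N:\ c\text{ divides }h(\lambda)\}.
\end{equation}
The function $u$ is the character $h/c$. Its divisor $B$ is the reduced toric
boundary of $X_c$.

\begin{defn}
A projective semistable reduction of $f$ of degree $c$ is a projective birational
morphism $\rho:Y\to X_c$, which is an isomorphism over $u\ne0$, such that $Y$ is
smooth and the divisor $Y_0$ of $u\circ\rho$ is reduced with simple normal
crossings.
\end{defn}

We do not assume that the torus acts on $Y$. We use the following standard fact,
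see \cite[Section 5]{JM}. Consider a smooth variety with a reduced simple normal
crossings divisor. Every divisorial valuation centered on it has nonnegative log
discrepancy. The log discrepancy is zero exactly when the valuation is monomial,
in the equations of the components, at the generic point of a stratum.

Let $\mathcal V$ be the set of positive integer multiples of the divisorial
valuations with log discrepancy zero for $(X_c,B)$. Applying the fact to a toric
resolution, we see that $(X_c,B)$ is log canonical and that $\mathcal V$ is the
set of nonzero points of $C\cap N_c$. The valuation $\nu_\lambda$ of such a point
assigns to a Laurent polynomial the least value of its exponents on $\lambda$.

\begin{theorem}\label{semistable}
If $f$ has a projective semistable reduction of degree $c$, then
\[
\ell(p,q)<2c\,(3\log_2c+8).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{dilation} it suffices to construct a regular unimodular
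triangulation of $cT$. Let $E_i$ be the components of $Y_0$, and write
\[
K_Y+Y_0=\rho^*(K_{X_c}+B)+\sum a_iE_i,\qquad a_i\ge0 .
\]
The log discrepancy of a valuation $\nu$ for $(X_c,B)$ is its log discrepancy for
$(Y,Y_0)$ plus $\sum a_i\nu(E_i)$. So the elements of $\mathcal V$ correspond
bijectively to the following data: a nonempty set $I$ of indices with $a_i=0$, a
component $Z$ of $\bigcap_{i\in I}E_i$, and positive integer weights
$(n_i)_{i\in I}$.

If $a_i=0$, let $\lambda_i\in C\cap N_c$ be the point given by $E_i$. Since $Y_0$
is reduced, $h(\lambda_i)=c$. Every character of the torus is a unit on $Y-Y_0$.
So at the generic point of $Z$ it is a unit times a monomial in the equations of
the $E_i$. It follows that the data $(Z,(n_i))$ correspond to the point
$\sum n_i\lambda_i$.

Thus every nonzero point of $C\cap N_c$ has exactly one such expression. Let $C_Z$
be the cone spanned by the $\lambda_i$, $i\in I$. Uniqueness shows that these
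vectors are linearly independent, and that the relative interiors of different
cones $C_Z$ are disjoint. The nonzero faces of $C_Z$ are the cones of the strata
containing $Z$. Existence now shows that the cones cover $C$, and that every point
of $C_Z\cap N_c$ is an integer combination of the $\lambda_i$. So the $C_Z$ cut
out a unimodular triangulation of $cT$. Its maximal cones are those for which $Z$
is a point.

It remains to prove regularity. As $X_c$ is affine, $Y$ has a very ample line
bundle. This bundle is trivial on the torus $Y-Y_0$. So it has the form
$\mathcal O(-A)$, with $A$ supported on $Y_0$, and its sections are Laurent
polynomials. The function $\lambda\mapsto\nu_\lambda(A)$ extends to a function
$\Phi$ on $C$ which is linear on each cone. For a maximal cone $C_Z$, let $\Phi_Z$
be the linear form that agrees with $\Phi$ on it.

Take two distinct points $Z$ and $Z'$ that give maximal cones. Choose a section
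$g$ of $\mathcal O(-A)$ which vanishes at $Z'$ but not at $Z$. Then
$\nu_\lambda(g)=\Phi_Z(\lambda)$ for all lattice points in the interior of $C_Z$.
So $\Phi_Z$ is one of the exponents of $g$. For every lattice point $\lambda$ in
the interior of $C_{Z'}$ we therefore have
\[
\Phi_Z(\lambda)\ge\nu_\lambda(g)>\Phi_{Z'}(\lambda).
\]
Hence the forms $\Phi_Z$ are distinct, and $\Phi$ is their minimum. So $-\Phi$ is
convex, and its maximal domains of linearity are the maximal cones.
\end{proof}

\subsection{Example}\label{example}
Take $p=F_{113}$ and $q=F_{114}$, so that $\ell(p,q)=112$. For $c=4$ the bound in
Theorem \ref{dilation} is $2\cdot4\cdot14=112$. So $4T(p,q)$ has no regular
unimodular triangulation. On the other hand it has a unimodular triangulation, by
the theorem of Kantor and Sarkaria \cite{KS}. A polytope with these two properties
was found earlier by Ohsugi and Hibi \cite{OH}, in dimension nine. The present
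example is a simplex of dimension three, the least possible dimension.

Since it is a simplex, the variety $X_4$ is a quotient $\CC^4/G$. Here
$G=N_4/4\ZZ^4$ is an abelian subgroup of $SL(4,\CC)$ of order $64q$. The
triangulation of Kantor and Sarkaria gives a crepant resolution of $\CC^4/G$. We
claim that there is no projective crepant resolution, toric or not.

Suppose $\rho:Y\to X_4$ is one. Let $\nu$ be the valuation of an exceptional
divisor. It has discrepancy zero, so its center lies in the singular locus, and
hence in the Cartier divisor $B$. Its log discrepancy for $(X_4,B)$ is
$1-\nu(B)\le0$. Therefore $\nu\in\mathcal V$ and $\nu(B)=1$. Since $X_4$ is
$\QQ$-factorial, there is a $\rho$-ample divisor $-A$ supported on the exceptional
divisors. The modules $\rho_*\mathcal O(-kA)$ are defined by toric valuations, so
they are spanned by monomials. Hence
$Y=\operatorname{Proj}\bigoplus_k\rho_*\mathcal O(-kA)$ is toric. Its fan gives a
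regular unimodular triangulation of $4T(p,q)$, which is impossible.

\end{document}
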